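\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\add}{\mathrel{+\!=}}

\begin{document}

\title{Distortion and roots in the automorphism group of the one-sided full shift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the automorphism group of the one-sided full shift on an alphabet $A$ contains a distortion element if and only if $|A| \geq 3$. For every prime $q < |A|$, we find a finitely generated subgroup with an element $F$ of infinite order, such that $F^m$ has word norm $\exp(O(\sqrt{\log m}))$ and $F$ has roots of all orders coprime to $q$. This disproves Olukoya's conjecture on core growth, and shows that a one-sided automorphism of infinite order can have infinitely many roots. When $|A|$ is not prime, we also determine which subgroups of $\Q$ embed in the group. The element $F$ is a self-simulating cellular automaton, whose program is built from commutators of controlled additions and therefore works on arbitrary tape contents.
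\end{abstract}

\section{Introduction}

The group $\Aut(A^\N)$ consists of the cellular automata in which information travels in only one direction, both forward and backward in time. It has order two when $|A| = 2$ \cite{He69}, and is infinite for larger alphabets \cite{BoFrKi90}. It arises as the monodromy group of a space of complex polynomials \cite{BlDeKe91}, and as a group of outer automorphisms of Higman--Thompson groups \cite{BlCaOl21}.

This group embeds in the two-sided group $\Aut(A^\Z)$, but is much more rigid. For instance, it does not contain all finite groups \cite{BoFrKi90}. The usual two-sided constructions rely on partial shifts, conveyor belts and moving Turing machine heads, and none of these is available.

This paper concerns two ways in which a cyclic subgroup can sit badly inside a group. An element $f$ of infinite order is \emph{distorted} if the word norm of $f^m$ is $o(m)$ in some finitely generated subgroup. Cyr, Franks, Kra and Petite \cite{CyFrKrPe18} asked whether automorphisms of subshifts can be distorted. Callard and Salo \cite{CaSa22} found such an element in $\Aut(A^\Z)$, with word norms $O(\log^4 m)$. It simulates a Turing machine, so it is not one-sided.

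An element may also have roots of infinitely many orders. The question of whether this happens for shift automorphisms of infinite order goes back to Boyle, Lind and Rudolph \cite{BoLiRu88}, in the two-sided setting. Olukoya \cite{Ol20} considered the one-sided question. He related it to the number of states in the core of the transducer computing $f^m$, and conjectured that this number grows exponentially in $m$ whenever $f$ has infinite order. The conjecture would rule out distortion in $\Aut(A^\N)$.

Our main result is that both phenomena occur in the one-sided group, for the same element. Write $\Z_{(q)}$ for the additive group of rationals whose denominator is coprime to $q$.

\begin{theorem}
\label{thm:Main}
Let $q$ be a prime and $|A| > q$. There are a finitely generated group $G \leq \Aut(A^\N)$ and an element $F \in G$ of infinite order such that
\begin{itemize}
\item the word norm of $F^m$ in $G$ is at most $\exp(O(\sqrt{\log m}))$, and
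\item there is an embedding $\Z_{(q)} \hookrightarrow G$ sending $1$ to $F$.
\end{itemize}
\end{theorem}

This is proved in Section~\ref{sec:Machine}. Taking $q = 2$ gives the optimal alphabet size for the following two consequences.

\begin{theorem}
\label{thm:Distortion}
The group $\Aut(A^\N)$ has a distortion element if and only if $|A| \geq 3$.
\end{theorem}

\begin{theorem}
\label{thm:Core}
If $|A| \geq 3$, then $\Aut(A^\N)$ has an element of infinite order whose core growth is at most $\exp(m^{o(1)})$. In particular the core growth conjecture is false. This element has zero topological entropy.
\end{theorem}

The roots in Theorem~\ref{thm:Main} are close to all that one can have.

\begin{theorem}
\label{thm:Rationals}
Let $|A| \geq 2$, and let $Z$ be a non-trivial subgroup of $\Q$.
\begin{itemize}
\item If $qZ \neq Z$ for some prime $q < |A|$, then $Z$ embeds in $\Aut(A^\N)$.
\item If $qZ = Z$ for all primes $q \leq |A|$, then it does not.
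\end{itemize}
\end{theorem}

This is a complete classification unless $|A|$ is an odd prime. For example, $\Z[1/3]$ embeds for three symbols, $\Z[1/2]$ for four, and $\Z[1/6]$ for six but not for four. These three theorems are proved in Section~\ref{sec:Corollaries}, and Section~\ref{sec:Questions} lists what we leave open.

Our main tool comes from Salo's construction of universal groups of cellular automata \cite[Section~3.1]{Sa22}. The commutator of two controlled actions is controlled by both conditions at once, so a fixed finite set of gates can test complicated conditions without any blank workspace. This trick descends from Barrington \cite{Ba89}, and the additive form we use is that of Ben-Or and Cleve \cite{BeCl92}.

We combine it with self-simulation by cells carrying an address and a clock, an idea of G\'acs \cite{Ga86}; see also \cite{DuRoSh12}. Hochman \cite{Ho11} used a hierarchy of simulations to build slow automorphisms of specially constructed subshifts. Such simulations normally work only on well-formed configurations. The commutators make ours work on all of them, and so turn it into an identity in a group. Roots are extracted from this identity much as for the Toeplitz subshift of \cite{Sa17}.

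\subsection{Outline of the proof}

For each large $w$ we define a finitely generated group $G_w$ acting on rows of cells, whose fields are numbers with $w$ digits in base $q$. The basic generators, called instructions, add to the data of a cell a function of the data of the two preceding cells.

A long block of cells can store one cell with $w+1$ digits per field. This gives an embedding $\psi : G_{w+1} \to G_w$. Using commutators, we write the image of each generator as a word in the instructions, and this word does not depend on $w$.

The automaton $F_w \in G_w$ reads from a table which instruction to perform at each time of its clock. We want the table to contain a word for $\psi(F_{w+1})$, which looks circular. However, looking up a bit of the table is itself an instruction, so the word does not depend on the size or contents of the table. We can thus write the word first and fill in the table afterwards.

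In one clock cycle, $F_w$ runs the word $q^w - 1$ times, and we obtain that
\[ F_w^{q^{2w}} \quad \text{is conjugate to} \quad \psi(F_{w+1})^{q^w - 1}. \]
Distortion follows because the right exponent is much smaller than the left one. Roots follow because the two exponents are coprime.

\section{Definitions}

\subsection{Conventions and terminology}

We have $0 \in \N$. The shift on $A^\N$ is $\sigma(x)_i = x_{i+1}$, and $\Aut(A^\N)$ is the group of homeomorphisms commuting with $\sigma$. The \emph{radius} $\rad(f)$ is the least $r$ such that $x_{[0,r]}$ determines $f(x)_0$. It is subadditive under composition.

Maps compose from right to left. The \emph{commutator} of $a$ and $b$ is the map that applies $a, b, a^{-1}, b^{-1}$ in this order. We write $|f|$ for word norm. If $P$ is a statement, $[P]$ is $1$ when $P$ holds and $0$ otherwise. The notation $x \add y$ stands for the map that replaces $x$ by $x + y$ and changes nothing else.

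Fix a prime $q$ for the rest of the construction. Fix $L = q^e$ so large that the numbers
\[ \ell = L/q^2, \qquad h = \lfloor \ell/8 \rfloor, \qquad s = \lfloor (h - 53)/2 \rfloor \]
satisfy $s \geq 1$ and
\begin{equation}
\label{eq:Codes}
2^s > 2L(L + s + 6).
\end{equation}
This is possible because $s$ grows linearly with $L$.

The \emph{parameters} are an integer $k \geq e$, sets $T_1, \ldots, T_s \subset [0, q^k - 1]$ called \emph{tables}, and an integer $w \geq k$ called the \emph{width}. They stay free until Section~\ref{sec:Machine}. Let $R_w = \Z/q^w\Z$, identified with $[0, q^w - 1]$, and put $\kappa = \kappa_w = q^w/L$.

\subsection{Tapes and the groups $G_w$}

A \emph{cell} of width $w$ is a tuple $(p,c,d,x) \in R_w^4$. Its \emph{slot} is $\lfloor p/\kappa \rfloor \in \Z/L\Z$, its \emph{time} is $c + q^w d \in \Z/q^{2w}\Z$, and its \emph{data} is $x$. A \emph{tape} is a finite sequence of cells $(p_i,c_i,d_i,x_i)$, numbered from $0$.

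Cell $i \geq 1$ is \emph{linked} if $p_i = p_{i-1} + \kappa$, $c_i = c_{i-1}$ and $d_i = d_{i-1}$. Cutting the tape before each cell that is not linked divides it into \emph{zones}. Along a zone, the time is constant and the slot increases by one from cell to cell. A cell is \emph{active} if it is not one of the first two cells of its zone.

Let $\Theta$ be the following list of $L + s + 6$ functions $\theta(u,v)$ from $R_w^2$ to $R_w$:
\begin{gather*}
1, \qquad \kappa, \qquad u, \qquad uv, \\
[u = 0], \qquad [q^k u = 0], \qquad [\lfloor u/\kappa \rfloor = j], \qquad [\lfloor u/q^{w-k} \rfloor \in T_a],
\end{gather*}
where $0 \leq j < L$ and $1 \leq a \leq s$. The functions on the second line are called \emph{tests}. The names of the entries of $\Theta$ do not depend on the parameters.

\begin{definition}
For $j \in \Z/L\Z$ and $\theta \in \Theta$, the \emph{instruction} $(j, \pm\theta)$ performs
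\[ x_i \add \pm\theta(x_{i-1}, x_{i-2}) \]
at every active cell $i$ with slot $j$. If $g$ is an instruction and $E$ is a set of times, then $g^E$ acts as $g$ on the zones whose time is in $E$, and trivially on the others. The \emph{tick} $\tau$ adds $1$ to the time of every cell. We let $G_w$ be the group generated by $\tau$, the instructions $g$, and the maps $g^{\{0\}}$. Word norms in $G_w$ refer to these generators.
\end{definition}

Since $L \geq 3$, an instruction does not read any data that it modifies. Thus $(j,\theta)$ and $(j,-\theta)$ are inverse bijections. All generators preserve the zones, and the instructions commute with $\tau$. We have
\begin{equation}
\label{eq:Single}
g^{\{t\}} = \tau^t g^{\{0\}} \tau^{-t},
\end{equation}
so $g^E \in G_w$ for every $E$.

Write every field in base $q$. Order the digits of a tape by cell, then by field in the order $p,c,d,x$, and then from least to most significant.

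\begin{lemma}
\label{lem:Triangular}
Every element of $G_w$ adds to each digit, modulo $q$, a function of the earlier digits. In particular, $G_w$ acts on initial segments of this digit sequence, and it acts on the tapes of any given length as a finite $q$-group.
\end{lemma}

\begin{proof}
The generators have this form, because in an addition the carry into a digit depends only on less significant digits. Maps of this form on a given number of digits constitute an iterated wreath product of copies of $\Z/q\Z$.
\end{proof}

\begin{lemma}
\label{lem:Embedding}
If $|A| > q$, then $G_w$ embeds in $\Aut(A^\N)$.
\end{lemma}

\begin{proof}
Suppose $A$ contains the digits $0, \ldots, q-1$ and another symbol $\#$. Let $Y \subset A^\N$ be the dense shift-invariant set of points ending in $\#\#\#\cdots$. Cut $y \in Y$ after each non-digit. The pieces are called \emph{blocks}. A block is \emph{full} if it has exactly $4w$ digits and is not the first block of $y$. A \emph{train} is a block that is not full, together with the maximal sequence of full blocks following it. The trains partition $y$.

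Read the digits of a train from right to left as a tape, one cell per block. If the leftmost block is too short, pad it on the left with arbitrary digits. If it is too long, ignore all but its last $4w$ digits. For $f \in G_w$, define $\hat f(y)$ by applying $f$ to each of these tapes and writing the result back, without the padding. By Lemma~\ref{lem:Triangular} this does not depend on the padding. The trains are preserved, so $f \mapsto \hat f$ is an action on $Y$. It is faithful, since every tape occurs as the sequence of full blocks of a train.

Let $f$ be a generator or the inverse of one. To compute the new value of a digit, it suffices to know the following: whether the next non-digit is within distance $4w$, the digits up to it, whether the next two blocks are full, and if so their contents. All of this is visible in a bounded interval to the right of the digit. Thus $\hat f$ is given by a one-sided local rule, and it extends to a continuous shift-commuting map on $A^\N$. Relations extend from $Y$ by density.
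\end{proof}

\section{Programs}

\subsection{Controlled additions}
\label{sec:Controlled}

Fix $b \in \{1,3\}$ and $a \in [0, q^2 - 1]$. Imagine each zone extended in both directions, with the slots continuing periodically. A \emph{window} is an interval of $b\ell$ cells that begins at slot $a\ell$ and meets the zone. The windows of a zone are disjoint, as $b\ell \leq L$.

Number the positions of a window from $0$ to $b\ell - 1$. In this section $x_z$ denotes the data at position $z$. A window is \emph{good} if its position $0$ belongs to the zone, and \emph{bad} otherwise. If the zone ends inside a good window, we pad the window with arbitrary data. This has no effect on the real cells.

For $2 \leq z < b\ell$, the instruction $(a\ell + z, \pm\theta)$ acts separately on each window and changes nothing else. On good windows it performs $x_z \add \pm\theta(x_{z-1}, x_{z-2})$. A \emph{program} is a word in these instructions, specified by their names alone.

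\begin{definition}
Let $\varphi$ be a function of $x_0, \ldots, x_{z-1}$, given for all values of the parameters. It is \emph{available at $z$} if a single program performs $x_z \add \varphi$ on all good windows, for all values of the parameters.
\end{definition}

\begin{lemma}
\label{lem:Available}
The following hold, provided the positions written to lie in $[2, b\ell - 1]$.
\begin{enumerate}
\item For $\theta \in \Theta$, the function $\theta(x_{z-1}, x_{z-2})$ is available at $z$. Sums and differences of functions available at $z$ are available at $z$.
\item If $\varphi$ is available at $z$, then it is available at $z+1$.
\item If $\varphi$ and $\varphi'$ are available at $z$, then $\varphi\varphi'$ is available at $z+2$.
\item If $1 \leq y < z$, then $[x_z = x_y]$ and $[x_z = x_y + \kappa]$ are available at $z+1$.
\item If $\varphi$ is available at $z$ and $z' \geq z+2$, then some program performs $x_{z'} \add \varphi$ on good windows and acts trivially on bad windows.
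\end{enumerate}
\end{lemma}

\begin{proof}
The first item is clear. For the second, the commutator of $x_z \add \varphi$ and $x_{z+1} \add x_z$ restores $x_z$, and adds $(x_z + \varphi) - x_z = \varphi$ to $x_{z+1}$.

For the third, the commutator of $x_z \add \varphi$ and $x_{z+2} \add x_{z+1}x_z$ is $x_{z+2} \add x_{z+1}\varphi$. By the second item, $x_{z+1} \add \varphi'$ is given by a program. Its commutator with $x_{z+2} \add x_{z+1}\varphi$ is $x_{z+2} \add \varphi\varphi'$.

For the fourth, $x_y$ and $x_y + \kappa$ are available at $z$ by the first two items. Subtract the relevant one from $x_z$, perform $x_{z+1} \add [x_z = 0]$, and undo the subtraction.

For the last, note that in a bad window position $2$ is either missing or not active. So the instruction $x_2 \add 1$ is trivial on bad windows. Starting from it, use the second item to obtain a program for $x_{z+1} \add 1$. Use this program as the one for $\varphi' = 1$ in the third item, and then use the second item to reach $z'$. Each step forms a commutator in which one entry is trivial on bad windows, so the result is trivial there too.
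\end{proof}

\subsection{Simulating wider cells}

In a zone, each cell whose slot is divisible by $\ell$ begins a \emph{supercell} of $\ell$ cells. The last supercell may be cut short by the end of the zone. The positions $h-1, 2h-1, \ldots, 8h-1$ of a supercell are its \emph{storage positions}.

Write each $U \in R_{w+1}$ as $U = U_0 + qU_1$, with $0 \leq U_0 < q$ and $U_1 \in R_w$. We store $U$ in the data at two consecutive storage positions. The most significant digit of the first is $U_0$, and the second is $U_1$. In this way the eight storage positions hold the fields $p,c,d,x$ of a cell of width $w+1$, in this order. The supercells of a zone then form a tape of width $w+1$, its \emph{inner tape}. A supercell that is cut short holds an initial segment of the digits of a cell.

For $f \in G_{w+1}$, let $\psi(f)$ apply $f$ to the inner tape of every zone and leave all other digits unchanged. Here $G_{w+1}$ is defined with the same $k$ and the same tables as $G_w$. By Lemma~\ref{lem:Triangular}, $\psi$ is a well-defined homomorphism into the permutations of tapes of width $w$. It is injective, since every tape of width $w+1$ is an inner tape.

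For $\beta \in \{0,1\}^s$, let $E(\beta)$ be the set of times $c + q^w d$ such that
\[ d \neq 0, \qquad q^k c = 0 \text{ in } R_w, \qquad [\lfloor c/q^{w-k} \rfloor \in T_i] = \beta_i \quad (1 \leq i \leq s). \]
The same notation is used in every width.

\begin{proposition}
\label{prop:Lift}
Let $f \in G_{w+1}$ be one of $\tau$, $g$, $g^{\{0\}}$ and $g^{E(\beta)}$, where $g$ is an instruction. Then $\psi(f)$ is equal to a word in the instructions of width $w$. The word depends only on the name of $f$, and not on the parameters.
\end{proposition}

\begin{proof}
Windows as in Section~\ref{sec:Controlled} are good precisely when their first supercell begins in the zone. Call the following functions on a window \emph{atoms}, where $y < z$ are storage positions:
\[ 1, \quad \kappa, \quad x_z, \quad \text{the tests applied to } x_z, \quad [x_z = x_y], \quad [x_z = x_y + \kappa]. \]
A \emph{polynomial} will mean a polynomial in atoms whose integer coefficients do not depend on the parameters.

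We first claim the following. Let $z \geq 2h - 1$ be a storage position, and let $\varphi$ be a polynomial of degree at most $s + 26$ that involves only storage positions before $z$. Then some program performs $x_z \add \varphi$ on good windows and is trivial on bad ones. Indeed, by Lemma~\ref{lem:Available} the atoms involved are available at $z - h + 1$. So $\varphi$ is available at $z - h + 1 + 2(s+25)$. This is at most $z - 2$, because $h \geq 2s + 53$, and the last item of the lemma applies.

Next we express functions of stored values $U, V \in R_{w+1}$ as polynomials. The indicator $[U_0 = i]$ is a sum of tests $[\lfloor x_z/\kappa \rfloor = j]$. Hence any fixed integer-valued function of $n$ stored low digits is a polynomial of degree at most $n$. Since $w \geq k \geq e$ and $\kappa_{w+1} = q\kappa_w$, we have
\begin{align*}
[U = 0] &= [U_0 = 0][U_1 = 0], \\
[q^k U = 0] &= [U_0 = 0][q^k U_1 = 0], \\
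\lfloor U/\kappa_{w+1} \rfloor &= \lfloor U_1/\kappa_w \rfloor, \\
\lfloor U/q^{w+1-k} \rfloor &= \lfloor U_1/q^{w-k} \rfloor, \\
[U = V] &= [U_0 = V_0][U_1 = V_1], \\
[U = V + \kappa_{w+1}] &= [U_0 = V_0][U_1 = V_1 + \kappa_w].
\end{align*}
So the first two tests of width $w+1$ have degree at most $2$, the remaining tests have degree $1$, and the two equalities have degree at most $3$.

Now let $X$ be a stored field other than $p$, and consider an operation
\begin{equation}
\label{eq:Operation}
X \add \Phi \cdot \theta(U,V)
\end{equation}
in $R_{w+1}$. Here $\theta \in \Theta$, and $\Phi$ is a $\{0,1\}$-valued polynomial of degree at most $s + 23$. We assume that $\Phi$, $U$ and $V$ involve only fields stored before $X$. Write $\theta(U,V) = \theta_0 + q\theta_1$ as above. Then \eqref{eq:Operation} amounts to first performing
\[ X_1 \add \Phi \cdot (\theta_1 + [X_0 + \theta_0 \geq q]), \]
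and then adding $\Phi \cdot (L/q)\kappa_w\theta_0$ to the data that holds $X_0$. As $(L/q)\kappa_w = q^{w-1}$, the second step changes only the most significant digit of this data.

In both steps, the factor multiplying $\Phi$ is a polynomial of degree at most~$3$:
\begin{itemize}
\item If $\theta$ is $1$ or a test, then $\theta_0 = \theta(U,V)$, $\theta_1 = 0$, and the carry is $\theta_0[X_0 = q-1]$.
\item If $\theta = \kappa_{w+1}$, then $\theta_0 = 0$, $\theta_1 = \kappa_w$, and there is no carry.
\item If $\theta = U$, then $\theta_0 = U_0$ and $\theta_1 = U_1$, and the carry is a function of $X_0, U_0$.
\item If $\theta = UV$, then $\theta_0$ is $U_0V_0$ modulo $q$, the carry is a function of $X_0, U_0, V_0$, and
\[ \theta_1 = \lfloor U_0V_0/q \rfloor + U_0V_1 + U_1V_0 + qU_1V_1. \]
\end{itemize}
By the claim, some program performs \eqref{eq:Operation} on good windows and is trivial on bad ones.

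For $f = \tau$, take $b = 1$. The tick is $c \add 1$ followed by $d \add [c = 0]$, and both have the form \eqref{eq:Operation}. Concatenating the programs for all $a \in [0, q^2-1]$ gives $\psi(\tau)$.

For the other maps, we may assume $g = (j, \theta)$, since the negative sign is obtained by inverting the word. Take $b = 3$. Let $X$, $U$ and $V$ be the data fields stored in the third, second and first supercell of the window. Let $\Phi$ be the condition that $f$ acts at the third of these inner cells. It is the product of
\begin{itemize}
\item six equalities saying that the second and third inner cells are linked, of total degree at most $18$,
\item a test of the slot, of degree $1$, and
\item the condition on the time, if there is one, of degree at most $s + 4$.
\end{itemize}
So $\Phi$ has degree at most $s + 23$, and we obtain a program for \eqref{eq:Operation}.

Every inner cell other than the first two of its inner tape is the third supercell of a good window, for exactly one $a$. The first two are not active, so $f$ does not change them. Finally, $f$ does not read any field that it modifies, so its additions may be performed in any order. Concatenating the programs for all $a$ gives $\psi(f)$.
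\end{proof}

In particular $\psi$ maps $G_{w+1}$ into $G_w$. Moreover, there is a constant $C \geq 2$, independent of the parameters, such that
\begin{equation}
\label{eq:Lipschitz}
|\psi(f)| \leq C|f| \qquad \text{for all } f \in G_{w+1}.
\end{equation}

\section{The self-simulating automaton}
\label{sec:Machine}

\subsection{Choosing the tables}

By \eqref{eq:Codes}, we can give the instructions $g$ distinct nonzero codes $\beta_g \in \{0,1\}^s$. Define
\[ F_w = \tau \circ \prod_g g^{E(\beta_g)} \in G_w. \]
The sets $E(\beta_g)$ are disjoint, so the order of the product does not matter. By Proposition~\ref{prop:Lift}, there is a word $W = g_{n-1} \cdots g_1 g_0$ in the instructions such that $\psi(F_{w+1}) = W$ in $G_w$, for all values of the parameters.

We now fix $k \geq e$ with $q^k \geq n$, and set
\[ T_a = \{ i \in [0, n-1] \;|\; \text{the $a$th bit of $\beta_{g_i}$ is $1$} \}. \]
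From here on only $w \geq k$ varies. Write $Q_w = q^{2w}$ and $\rho_w = q^w - 1$.

\begin{lemma}
\label{lem:Renormalization}
We have $|F_w| \leq 4Q_w^2$, and there is $\Pi_w \in G_w$ with $|\Pi_w| \leq 3Q_w^3$ such that
\begin{equation}
\label{eq:Main}
F_w^{Q_w} = \Pi_w \, \psi(F_{w+1})^{\rho_w} \, \Pi_w^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Put $Q = Q_w$. On a zone with time $t \in [0, Q-1]$, the map $F_w$ applies some $\gamma_t$ and then ticks. By the choice of the tables, $\gamma_t = g_i$ if $t = iq^{w-k} + q^w d$ with $0 \leq i < n$ and $d \neq 0$. For all other $t$, the map $\gamma_t$ is the identity.

Let $P_t = \gamma_{t-1} \cdots \gamma_0$. Each of the $\rho_w$ nonzero values of $d$ contributes one copy of $W$, so $P_Q = W^{\rho_w}$. Instructions commute with $\tau$, and $\tau^Q$ is trivial. Hence on a zone with time $t$, the map $F_w^Q$ acts as
\[ \gamma_{t-1} \cdots \gamma_0 \, \gamma_{Q-1} \cdots \gamma_t = P_t W^{\rho_w} P_t^{-1}. \]
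Let $\Pi_w$ act as $P_t$ on the zones with time $t$, for each $t$. Then \eqref{eq:Main} holds.

By \eqref{eq:Single}, each $g^{\{t\}}$ has norm at most $3Q$. The map $\Pi_w$ is a product of at most $Q^2$ such elements, and $F_w$ is a product of $\tau$ and at most $Q$ of them.
\end{proof}

\begin{lemma}
\label{lem:Order}
Each $F_w$ has infinite order.
\end{lemma}

\begin{proof}
Suppose $F_w$ has finite order $o$. Since $F_w$ advances the time by one, $Q_w$ divides $o$. By \eqref{eq:Main} and the injectivity of $\psi$, the element $F_{w+1}^{\rho_w}$ has order $o/Q_w$. So $F_{w+1}$ has finite order. This order is a power of $q$ by Lemma~\ref{lem:Triangular}, and $\rho_w$ is coprime to $q$, so it equals $o/Q_w$. Repeating the argument gives an infinite decreasing sequence of positive integers.
\end{proof}

\subsection{Distortion}

\begin{lemma}
\label{lem:Norm}
In $G_k$ we have $|F_k^m| \leq \exp(O(\sqrt{\log m}))$.
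\end{lemma}

\begin{proof}
For real $y \geq 0$, let $M_w(y)$ be the maximum of $|F_w^m|$ over integers $0 \leq m \leq y$. Write $m = aQ_w + b$ with $0 \leq b < Q_w$. By \eqref{eq:Main},
\[ F_w^m = F_w^b \, \Pi_w \, \psi(F_{w+1}^{a\rho_w}) \, \Pi_w^{-1}, \]
and $a\rho_w \leq m/q^w$. Lemma~\ref{lem:Renormalization} and \eqref{eq:Lipschitz} give
\[ M_w(y) \leq 10q^{6w} + C M_{w+1}(y/q^w). \]
Apply this $J$ times, starting from $w = k$. The argument $y$ is divided by at least $q^{J(J-1)/2}$, so it drops below $1$ for some $J = O(\sqrt{\log y})$. Since $M_w$ vanishes on $[0,1)$, we get
\[ M_k(y) \leq \sum_{j < J} 10\, C^j q^{6(k+j)} = \exp(O(J)). \qedhere \]
\end{proof}

\subsection{Roots}

In a finite $q$-group, the map $f \mapsto f^n$ is a bijection whenever $n$ is coprime to $q$. So Lemma~\ref{lem:Triangular} lets us define $F_w^\alpha$ for every $\alpha \in \Z_{(q)}$, as a permutation of the tapes of each length. The map $\alpha \mapsto F_w^\alpha$ is a homomorphism. If $H \in G_w$ satisfies $H^n = F_w^a$ with $n$ coprime to $q$, then $H = F_w^{a/n}$. It remains to see that these permutations lie in the group.

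\begin{lemma}
\label{lem:Roots}
We have $F_k^\alpha \in G_k$ for all $\alpha \in \Z_{(q)}$.
\end{lemma}

\begin{proof}
Suppose $n$ is coprime to $q$ and $F_{w+1}^{1/n} \in G_{w+1}$. Let
\[ H = \Pi_w \, \psi(F_{w+1}^{1/n}) \, \Pi_w^{-1} \in G_w. \]
By \eqref{eq:Main} we have $H^{n\rho_w} = F_w^{Q_w}$, so $H = F_w^{Q_w/(n\rho_w)}$. Choose integers $a,b$ with $an\rho_w + bQ_w = 1$. Then
\[ F_w^{1/(n\rho_w)} = F_w^a H^b \in G_w. \]
Starting from $n = 1$ in any width and descending to width $k$, we find that $F_k^{1/(\rho_k \rho_{k+1} \cdots \rho_w)} \in G_k$ for all $w \geq k$. Every positive integer coprime to $q$ divides $\rho_w = q^w - 1$ for some $w \geq k$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $G$ and $F$ be the images of $G_k$ and $F_k$ under the embedding of Lemma~\ref{lem:Embedding}. By Lemma~\ref{lem:Order}, $F$ has infinite order, and Lemma~\ref{lem:Norm} is the bound on word norms. Lemma~\ref{lem:Roots} gives a homomorphism $\Z_{(q)} \to G$ sending $1$ to $F$. It is injective, because every non-trivial subgroup of $\Z_{(q)}$ contains a positive integer.
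\end{proof}

\section{Corollaries}
\label{sec:Corollaries}

\subsection{Distortion and core growth}

\begin{proof}[Proof of Theorem~\ref{thm:Distortion}]
For $|A| \geq 3$, apply Theorem~\ref{thm:Main} with $q = 2$. For $|A| \leq 2$ the group is finite \cite{He69}.
\end{proof}

An automorphism $f$ of radius at most $r$ is computed by a transducer that reads its input from right to left, and whose state is the last $r$ symbols read. Its $m$-fold composition computes $f^m$. The \emph{core} of this composition consists of the states that occur after arbitrarily long inputs, namely the tuples
\begin{equation}
\label{eq:Core}
\big( x_{[0,r-1]}, \; f(x)_{[0,r-1]}, \; \ldots, \; f^{m-1}(x)_{[0,r-1]} \big), \qquad x \in A^\N.
\end{equation}
The \emph{core growth} of $f$ is the size of the core as a function of $m$. Minimizing the transducers, before or after composing, can only decrease it. So the upper bound below holds under either convention.

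\begin{proof}[Proof of Theorem~\ref{thm:Core}]
Take $F$ from Theorem~\ref{thm:Main} with $q = 2$. Since the radius is subadditive, $\rad(F^j) = O(|F^j|)$. Hence $\max_{j < m} \rad(F^j) \leq m^{o(1)}$. For any fixed $r$, the tuple \eqref{eq:Core} for $F$ is therefore determined by the first $r + m^{o(1)}$ symbols of $x$, and there are at most $\exp(m^{o(1)})$ such tuples. The topological entropy of $F$ is the supremum over $r$ of the exponential growth rate of this count, so it is zero.
\end{proof}

\subsection{Subgroups of the rationals}

\begin{proof}[Proof of Theorem~\ref{thm:Rationals}]
Suppose $qZ \neq Z$, where $q < |A|$, and take $z \in Z \setminus qZ$. For any $z' \in Z$, the group $\langle z, z' \rangle$ is cyclic, and $z$ is a multiple of its generator by an integer coprime to $q$. Thus $z'/z \in \Z_{(q)}$. Division by $z$ embeds $Z$ in $\Z_{(q)}$, and Theorem~\ref{thm:Main} applies.

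Now suppose $qZ = Z$ for all primes $q \leq |A|$, and let $Z$ act on $A^\N$ by automorphisms. Every homomorphism from $Z$ to a group whose order is a power of $|A|!$ is trivial. In particular $Z$ fixes each of the $|A|$ constant points. Let $y$ be one of them. For each $m$, the words of length at most $m$ form a finite $|A|$-ary tree, where $u$ is the parent of $au$. The group $Z$ acts on this tree through its action on the points $uy$. The order of the automorphism group of the tree is a power of $|A|!$, so $Z$ fixes all these points. They are dense as $m$ varies, so the action is trivial.
\end{proof}

\section{Questions}
\label{sec:Questions}

For $|A| = 2$, no non-trivial subgroup of $\Q$ embeds. When $|A|$ is an odd prime, Theorem~\ref{thm:Rationals} leaves the case $q = |A|$ undecided, because Lemma~\ref{lem:Embedding} needs one symbol that is not a digit.

\begin{question}
Does $\Z[1/2]$ embed in $\Aut(\{0,1,2\}^\N)$?
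\end{question}

Our bound on word norms is smaller than every power of $m$, but larger than the two-sided bound of \cite{CaSa22}. The loss comes from the fact that the width grows by only one digit per level.

\begin{question}
Does $\Aut(A^\N)$ contain an element $f$ of infinite order such that $|f^m|$ is polylogarithmic in $m$, or even $O(\log m)$?
\end{question}

The identity \eqref{eq:Main} resembles a Baumslag--Solitar relation, but $\psi$ stretches space and is not a conjugation. Our method therefore does not decide the following. We do not know the answer for $\Aut(A^\Z)$ either; see \cite{CaSa22,KiRo90}.

\begin{question}
Does $\Aut(A^\N)$ contain the Baumslag--Solitar group $\mathrm{BS}(1,2)$, or the discrete Heisenberg group, for some alphabet $A$?
\end{question}

\end{document}
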